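\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\J}{\mathcal J}
\newcommand{\OO}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\bb}{\mathfrak b}
\newcommand{\RR}{\mathfrak R}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}
\title[Flips for foliations on log canonical varieties]{On the existence of flips for foliations on log canonical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that flips exist for log canonical foliations of any rank on log canonical varieties of any dimension. The foliation need not be algebraically integrable. In the same generality we prove the base point free theorem and finite generation of adjoint rings.
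\end{abstract}

\maketitle

\section{Introduction}

Our purpose is to prove:

\begin{theorem}\label{t_flip}
Let $\F$ be a foliation on a normal complex variety $X$, and let $\Delta\geq0$ be a $\Q$-divisor such that $(\F,\Delta)$ is log canonical. Assume that $X$ is log canonical, or more generally that $(X,B)$ is log canonical for some $\Q$-divisor $0\leq B\leq\Delta$. Let $f\colon X\to Z$ be a small projective birational morphism to a normal variety, such that $-(K_\F+\Delta)$ is relatively ample.

Then the flip of $f$ exists.
\end{theorem}

We work throughout with the divisors
$$K_t=tK_\F+(1-t)K_X,\qquad t\in[0,1]\cap\Q,$$
and we prove \eqref{t_flip} for each of them. We call $(X,\F,\Delta,t)$ a \textit{log canonical structure} if $K_t+\Delta$ is log canonical and there is a divisor $B$ as in \eqref{t_flip}; see \eqref{d_structure}. If $t<1$ and $K_X$ is $\Q$-Cartier, the second condition follows from the first, by \eqref{l_dlt}. The method gives two further results:

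\begin{theorem}\label{t_finite}
Let $(X,\F,\Delta,t)$ be a log canonical structure, where $X$ is projective over an affine variety. Let $A_1,\dots,A_l$ be ample $\Q$-divisors and put $D_i=K_t+\Delta+A_i$.

Then the ring $\bigoplus_{m\in\mathbb N^l}H^0(X,\lfloor\sum m_iD_i\rfloor)$ is finitely generated.
\end{theorem}

\begin{theorem}\label{t_compare}
Let $(X,\F,\Delta,t)$ be a log canonical structure, where $X$ is projective over an affine variety. Let $L$ be a nef $\R$-Cartier divisor such that $L-(K_t+\Delta)$ is ample.

Then there is a log canonical pair $(X,B')$ and a number $\lambda>0$ such that $\lambda L-(K_X+B')$ is ample. In particular $L$ is semiample.
\end{theorem}

\begin{corollary}\label{c_mmp}
Let $(X,\F,\Delta,t)$ be a log canonical structure, where $X$ is projective and $\Q$-factorial.

Then one can run a $(K_t+\Delta)$-MMP, all of whose varieties are $\Q$-factorial and log canonical. If $A$ is an ample $\Q$-divisor and $K_t+\Delta+A$ is pseudo-effective, then $K_t+\Delta+A$ has a minimal model.
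\end{corollary}

The classical case is $\F=T_X$ and $B=\Delta$. Following the strategy of Shokurov, Hacon and M\textsuperscript{c}Kernan \cite{HM} constructed kawamata log terminal flips in dimension $n$, assuming the real MMP in dimension $n-1$. This assumption was removed in \cite{BCHM}. Birkar \cite{Birkar12} and Hacon and Xu \cite{HX} then constructed log canonical flips, and Hashizume and Hu \cite{HH} found good minimal models for log canonical pairs whose boundary has an ample part. We use all of these results.

For foliations on threefolds, flips were constructed by Cascini and Spicer \cite{CS21,CS20}, and for the divisors $K_t$ in corank one by Mascharak and Vassiliadis \cite{MV}. In higher dimensions there are results for foliations by curves \cite{McQ} and for smooth foliations of corank one \cite{CS26b}. For algebraically integrable foliations on kawamata log terminal varieties, flips and finite generation are due to \cite{CHLX,LMX,CHL24,CHL25}. The survey \cite{CS26a} describes the subject. Its Question 6.5 asks if a sequence of foliated flips is a sequence of flips for some log canonical pair; the proof of \eqref{t_flip} shows that this is so for a single flip. We do not prove termination of flips, and we do not know if the condition $B\leq\Delta$ can be dropped.

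The usual induction on the dimension needs a resolution of the singularities of $\F$, which is not known to exist. Instead we reduce to ordinary pairs, in three steps.

The first step, \S\ref{s_wronskian} and \S\ref{s_zariski}, constructs a Zariski decomposition of $K_t+\Delta$, when this divisor is big and satisfies a uniform klt condition. We let a fat point of the cone over $X$ degenerate along a valuation $v$. Wronskians along the leaves show that the limit is not invariant under scaling. Hence the asymptotic order of vanishing along $v$ can be read off from finitely many Pl\"ucker coordinates.

The second step, \S\ref{s_contract}, applies this to perturbations on a dlt model. Using the theorem of Campana and P\u aun \cite{CP}, we find that a divisor close to $\lambda L-(K_X+B)$ is asymptotically log canonical at each divisor over $X$.

If $(X,B)$ is kawamata log terminal, it is now easy to find $B'$. In general a small error along a log canonical centre cannot be absorbed, and $X$ may carry no klt pair at all. The third step, \S\ref{s_extend}, removes this error by lifting sections from the centres, starting with the largest. It does not involve $\F$.

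Several ideas are borrowed. Limits of fat points go back to Angehrn and Siu \cite{AS}, and the filtration of \S\ref{s_zariski} is a sum of two filtrations as in Xu and Zhuang \cite{XZ}. We extract a valuation from it by the method of Berkovich \cite{Berkovich}, and \eqref{l_izumi} is modelled on Jonsson and Musta\c t\u a \cite{JM}. The principle that the singularities of $K_t$ control those of $X$ appears in \cite{CHL24,MV}. The proof of \eqref{l_null} follows Birkar's proof of Nakamaye's theorem \cite{Birkar17}. Finally, \eqref{t_uniform} is related to the comparison of base loci made for klt varieties in \cite{CDB}.

\section{Notation and conventions}\label{s_notation}

The ground field is $\CC$. We fix an affine variety $Z$. Unless we say otherwise, varieties are projective over $Z$, and the words ample, nef, big and pseudo-effective are meant relative to $Z$. Boundaries are rational. The log discrepancy of a divisor $F$ over $X$ is written $a(F;X,B)$. We extend it linearly to the valuations $c\ord_F$, $c\geq0$. The \textit{strata} of a simple normal crossings (snc) divisor on $Y$ are the irreducible components of the intersections of its components, together with $Y$.

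A \textit{semivaluation} on $X$ is a real valuation, trivial on $\CC$, of the function field of a subvariety, which has a centre on that subvariety. The subvariety is its \textit{support}. Semivaluations form a compact Hausdorff space $X^\beth$, on which every ideal $\mathfrak a$ defines a continuous function $\xi\mapsto\xi(\mathfrak a)\in[0,\infty]$; see \cite{Berkovich,Thuillier}. Sections of line bundles are evaluated using a generator at the centre. If $M$ is $\Q$-Cartier, $\bb_k(M)$ denotes the base ideal of $|kM|$, and
$$\sigma_\xi(M)=\inf_k\xi(\bb_k(M))/k.$$
The function $\sigma_F=\sigma_{\ord_F}$ extends continuously to big $\R$-divisors, and vanishes on those which are nef.

We use the following facts on multiplier ideals; the proofs in \cite[Chapters 9 and 11]{Laz} work over $Z$. Each smooth variety $Y$ carries an ample divisor $A_Y$ such that, for every big Cartier divisor $D$ and every semivaluation $\xi$, the sheaf $\J(\|D\|)\otimes\OO_Y(D+A_Y)$ is globally generated,
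$$\J(\|mD\|)\subset\J(\|D\|)^m\qquad\text{and}\qquad\xi(\J(\|D\|))\leq\sigma_\xi(D).$$
Likewise, if $G\geq0$ is a $\Q$-divisor then $\xi(\J(G))\leq\xi(G)$, and $\J(G)\otimes\OO_Y(N+A_Y)$ is globally generated if $N$ is Cartier and $N-G$ is nef.

A \textit{foliation} of rank $r\geq1$ on a normal variety $X$ of dimension $n$ is a saturated subsheaf $\F\subset T_X$ of rank $r$, closed under the Lie bracket. We put $K_\F=-c_1(\F)$, and we keep the name $\F$ on birational models. For a prime divisor $F$, put $\iota(F)=0$ if $F$ is invariant and $\iota(F)=1$ otherwise.

\begin{definition}\label{d_structure}
Let $\Delta\geq0$ be such that $K_t+\Delta$ is $\Q$-Cartier. If $F$ is a prime divisor on a normal birational model $g\colon Y\to X$, write $g^*(K_t+\Delta)=K_{t,Y}+\Delta_Y$ and put
$$a_t(F)=t\iota(F)+1-t-\operatorname{mult}_F\Delta_Y.$$
We say that $K_t+\Delta$ is \textbf{log canonical} if $a_t(F)\geq0$ for all $F$. If in addition $(X,B)$ is log canonical for some $0\leq B\leq\Delta$, we call $(X,\F,\Delta,t)$ a \textbf{log canonical structure}.
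\end{definition}

If $S$ is reduced, put $K_\F^S=K_\F+\sum_{F\subset S}\iota(F)F$. At the generic points of $S$, restriction of forms to the leaves maps $\Omega^r(\log S)$ onto $\OO(K_\F^S)$. Fix a positive integer $q$ such that $qt$ and $q\Delta$ are integral and $q(K_t+\Delta)$ is Cartier. For non-zero rational functions $x_1,\dots,x_n$, we regard
$$[x]=(\dlog x_1\wedge\dots\wedge\dlog x_r|_\F)^{qt}\,(\dlog x_1\wedge\dots\wedge\dlog x_n)^{q(1-t)}$$
as a rational section of $\OO_X(q(K_t+\Delta))$. At the generic point of $F$, the forms $\dlog x_i$ lie in $\Omega^1(\log F)$, and for suitable $x$ they are a basis. Therefore
\begin{equation}\tag{$*$}\label{e_bracket}
a_t(F)=\max_x\bigl(-\ord_F[x]/q\bigr).
\end{equation}

We will need two theorems.

\begin{theorem}[{Ambro, Fujino; \cite[Theorem 6.3]{Fujino}}]\label{t_vanish}
Let $g\colon Y\to X$ be a projective morphism, where $Y$ is smooth. Let $\Theta$ be an snc divisor with coefficients in $[0,1]$, and let $N$ be a Cartier divisor.
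\begin{enumerate}
\item If $N-(K_Y+\Theta)$ is $g$-semiample, the support of any non-zero local section of $R^ig_*\OO_Y(N)$ contains the generic point of the image of a stratum of $\lfloor\Theta\rfloor$.
\item If $N-(K_Y+\Theta)$ is $\Q$-linearly equivalent to the pullback of an ample divisor, then $H^j(X,R^ig_*\OO_Y(N))=0$ for $j>0$.
\end{enumerate}
\end{theorem}

In (2) we may allow a further semiample summand, by adding a general member of it to $\Theta$.

\begin{theorem}[{Campana, P\u aun; \cite[Theorem 1.3]{CP}}]\label{t_cp}
Let $Q$ be smooth and projective over $\CC$, and let $\Theta$ be an snc divisor with coefficients in $[0,1]$, such that $K_Q+\Theta$ is pseudo-effective. Let $\pi$ be a cover adapted to $\Theta$ and let $\gamma$ be a movable curve class on $Q$.

Then every quotient of the orbifold cotangent bundle $\pi^*\Omega^1(Q,\Theta)$ has non-negative degree on $\pi^*\gamma$.
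\end{theorem}

Here, if $\Theta=\sum\theta_i\{z_i=0\}$ locally, then $\pi^*\Omega^1(Q,\Theta)$ is generated by the forms $z_i^{-\theta_i}dz_i$.

\section{Reduction to ordinary pairs}\label{s_reduction}

The remaining sections are devoted to:

\begin{theorem}\label{t_key}
Let $(X,\F,\Delta,t)$ be a log canonical structure, with $B$ as in \eqref{d_structure}. Let $D$ be a big $\R$-Cartier divisor such that $D-(K_t+\Delta)$ is ample.

Then there is a rational number $\lambda>0$ and a $\Q$-Cartier divisor $C\geq0$ such that
\begin{enumerate}
\item $\lambda D-(K_X+B+C)$ is ample, and
\item $a(F;X,B+C)\geq-\lambda\sigma_F(D)$ for every $F$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{l_bundle}
Let $(X,\F,\Delta,t)$ be a log canonical structure. Let $\pi\colon X'\to X$ be the projectivisation of a sum of $l+1$ line bundles, and let $T$ be the sum of the coordinate hyperplanes.

Then $(X',\pi^{-1}\F,\pi^*\Delta+T,t)$ is a log canonical structure, with $\pi^*B+T$ in the role of $B$, and its log canonical divisor is $\pi^*(K_t+\Delta)$.
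\end{lemma}
\begin{proof}
The last statement holds as $K_{X'/X}+T\sim0$. If $u_1,\dots,u_l$ are torus coordinates on the generic fibre, then $[u,x]=\pi^*[x]$. A divisorial valuation of $\CC(X')$ restricts to $c\ord_F$ on $\CC(X)$, for some $F$ and $c\geq0$. Thus \eqref{e_bracket} shows that its log discrepancy is at least $c\,a_t(F)$. The same argument, with $t=0$, applies to $\pi^*B+T$.
\end{proof}

\begin{lemma}\label{l_implies}
\eqref{t_key} implies \eqref{t_finite} and \eqref{t_compare}.
\end{lemma}
\begin{proof}
We start with \eqref{t_compare}. Apply \eqref{l_bundle} to $\OO_X\oplus\OO_X(A)$, where $A$ is ample. The tautological divisor $H$ is nef and big, and is trivial on a component $T_0\simeq X$ of $T$. So $\pi^*L+H$ is nef and big, and \eqref{t_key} applies to it. The resulting pair $(X',\pi^*B+T+C)$ is log canonical. By adjunction to $T_0$, we may take $B'=B+C|_{T_0}$. Semiampleness follows from the base point free theorem for log canonical pairs \cite[Theorems 13.1 and 17.1]{Fujino}.

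For \eqref{t_finite}, we may add to the list an ample divisor $D_0$ of the same form, since the original ring is a quotient of the new one. Pick $e$ such that every $eD_i$ is Cartier and apply \eqref{l_bundle} to $\bigoplus\OO_X(eD_i)$. The tautological divisor $H$ is big, $H/e-\pi^*(K_t+\Delta)$ is ample, and the section ring of $H$ is a truncation of our ring. Thus it suffices to treat a single big divisor $D$.

By \eqref{t_key}, $\lambda D=K_X+B+C+A$, where $A$ is ample. By \cite{FH} there is a log canonical modification $g\colon X_1\to X$. That is, $(X_1,B_1)$ is log canonical and $K_{X_1}+B_1$ is $g$-ample, where $B_1$ is the reduced exceptional divisor plus the strict transform of $B+C$, with coefficients truncated at one. By negativity,
$$K_{X_1}+B_1+g^*A=\lambda g^*D-N,$$
where $N\geq0$. A component $F$ of $N$ has coefficient $-a(F;X,B+C)\leq\lambda\sigma_F(D)$. So the section rings of $D$ and of $K_{X_1}+B_1+g^*A$ have a common truncation. For small rational $\eta>0$,
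$$(1+\eta)(K_{X_1}+B_1+g^*A)=K_{X_1}+B_1+A',$$
where $A'$ is ample. A big divisor of this form has a good minimal model \cite[Theorem 1.5]{HH}, and so its section ring is finitely generated.
\end{proof}

\section{Wronskians and valuations}\label{s_wronskian}

\begin{definition}\label{d_uniform}
We say that $K_t+\Delta$ is \textbf{uniformly klt} if $t<1$ and there is a resolution $\tilde X\to X$ and $\epsilon>0$ such that $a_t(F)\geq\epsilon\,a(F;\tilde X,0)$ for all $F$.
\end{definition}

In this section and the next, $K_t+\Delta$ is big and uniformly klt. We put $L=q(K_t+\Delta)$ and $\RR=\bigoplus_{m\geq0}H^0(X,mL)$.

\begin{lemma}\label{l_izumi}
Let $G\geq0$ be a divisor on $\tilde X$. There is a constant $C_G$ such that $\xi(G)\leq C_G$ for every real valuation $\xi$ centred on $X$ which satisfies $-\xi([x])\leq q(n+2)$ for all $x$.
\end{lemma}
\begin{proof}
Consider resolutions $Y\to\tilde X$, together with a reduced snc divisor $E$ containing the exceptional locus. The image of
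$$\Omega^r_Y(\log E)^{\otimes qt}\otimes\Omega^n_Y(\log E)^{\otimes q(1-t)}$$
in the rational sections of $L$ is $\mathfrak p_Y\cdot\OO_Y(L)$, for a fractional ideal $\mathfrak p_Y$. For a valuation $v$ put
$$\alpha_Y(v)=v(K_{Y/\tilde X}+E),\qquad\beta_Y(v)=-v(\mathfrak p_Y)/q.$$
As $\Omega_Y^1(\log E)$ has local bases of the form $\dlog x_i$, we have $\beta_Y(\xi)\leq n+2$. If $F$ is a component of $E$, then $\alpha_Y(F)=a(F;\tilde X,0)$ and $\beta_Y(F)=a_t(F)$.

Suppose that $Y'$ dominates $Y$ and $E'$ contains the inverse image of $E$. Over the ring of $v$, the inclusion $\Omega^1_Y(\log E)\subset\Omega^1_{Y'}(\log E')$ has determinant of value $\alpha_{Y'}(v)-\alpha_Y(v)$. The determinant kills the cokernel of the $r$-th exterior power. Hence
$$0\leq(1-t)(\alpha_{Y'}-\alpha_Y)\leq\beta_{Y'}-\beta_Y\leq\alpha_{Y'}-\alpha_Y.$$
As $t<1$, the numbers $\alpha_Y(\xi)$ are bounded. Pick $Y$ such that $\alpha_{Y'}(\xi)-\alpha_Y(\xi)\leq1$ for all higher $Y'$. Then pick $Y'$ on which $\mathfrak p_Y$ and $G$ become divisors supported on $E'$. The inequality
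$$\epsilon\alpha_{Y'}\leq\beta_Y+\alpha_{Y'}-\alpha_Y$$
holds at each component of $E'$. Both sides are given by divisors supported on $E'$, so it holds at $\xi$. Thus $\epsilon\alpha_{Y'}(\xi)\leq n+3$. In the same way, if $(\tilde X,cG)$ is log canonical with $c>0$, then $c\,\xi(G)\leq\alpha_{Y'}(\xi)$.
\end{proof}

Let $p\colon V=\operatorname{Spec}_X\bigoplus_{m\in\mathbb Z}\OO_X(mL)\to X$. This is a $\mathbb G_m$-torsor, on which the elements of $\RR$ are functions. The foliation $\G=p^{-1}\F$ has rank $r+1$, and equivariantly $K_\G=p^*K_\F$ and $K_V=p^*K_X$.

Fix $j\geq1$. Near a smooth point of $V$ at which $\G$ is a subbundle, pick functions $z_0,\dots,z_r$ whose differentials are a basis of $\G^*$. The dual vector fields $\partial_i$ commute, as $\G$ is a foliation. The \textit{Wronskian} of $\binom{j+r+1}{r+1}$ functions $f_i$ is
$$W_\G(f_\bullet)=\det(\partial^\alpha f_i)_{|\alpha|\leq j}\cdot(dz_0\wedge\dots\wedge dz_r|_\G)^{a},$$
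where
$$a=\sum_{|\alpha|\leq j}\alpha_0=\frac{j}{r+2}\binom{j+r+1}{r+1}.$$
It is the determinant of the $j$-jets of the $f_i$ along the leaves, so it does not depend on $z$. Define $W_{T_V}$ in the same way, and call its exponent $b$. Put $l=ab$. Let $W_j$ be the product of $qtb$ copies of $W_\G$ and $q(1-t)a$ copies of $W_{T_V}$, each with its own arguments. It takes values in $p^*(lqK_t)$. Since $X$ is normal and $\Delta\geq0$, we get a multilinear map
$$W_j\colon\RR\times\dots\times\RR\longrightarrow\RR,$$
which raises the total degree by $l$. The number of its arguments is $o(l)$ as $j\to\infty$. Put $c_i=q$ for $0\leq i\leq r$, $c_i=q(1-t)$ for $r<i\leq n$, and $c=\sum c_i$. Each term of $W_j$ involves $cl$ differentiations in all.

For non-zero $y_0,\dots,y_n\in\RR_m$, $m>0$, put $x_i=y_i/y_0$ and $\{y\}=[x]\prod y_i^{c_i}$. This is an element of $\RR_{cm+1}$, since up to a constant it is
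$$(dy_0\wedge\dots\wedge dy_r|_\G)^{qt}(dy_0\wedge\dots\wedge dy_n)^{q(1-t)}.$$
Note that $\{gy\}=g^c\{y\}$ for homogeneous $g$.

\begin{definition}\label{d_filtration}
A \textbf{Wronskian filtration} is a function $u\colon\RR\to[0,\infty]$, zero on $\CC^*$, such that $u(0)=\infty$, $u(f+g)\geq\min(u(f),u(g))$, $u(fg)\geq u(f)+u(g)$, and for every $j$,
$$u(W_j(f_\bullet))\geq\sum u(f_i)-cl.$$
\end{definition}

We put $\hat u(f)=\lim u(f^e)/e\geq u(f)$. As $L$ is big, we may fix a homogeneous $h_0\in\RR$ of positive degree such that $\{h_0\neq0\}\subset X$ is non-empty, affine, smooth, and disjoint from $\Delta$ and from the singular locus of $\F$.

\begin{lemma}\label{l_valuation}
Let $u$ be a Wronskian filtration, and let $h$ be a homogeneous multiple of $h_0$ such that $\hat u(h)\leq\deg h$.

Then there is a real valuation $\xi$ centred on $X$, and a number $0\leq\theta\leq\hat u(h)/\deg h$, such that
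\begin{enumerate}
\item $u(s)\leq\xi(s)-m\sigma_\xi(L)+m\theta$ for every $s\in\RR_m$, and
\item $-\xi([x])\leq q(n+2)$ for every $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first show that $\phi=\hat u$ satisfies
\begin{equation}\tag{$\dagger$}\label{e_jac}
\phi(\{y\})\geq\sum c_i\phi(y_i)-c.
\end{equation}
We may assume that $\{y\}\neq0$. Evaluate each copy of $W_\G$ on the monomials of degree at most $j$ in $y_0,\dots,y_r$, and each copy of $W_{T_V}$ on those in $y_0,\dots,y_n$. Taking $z=y$ the matrices are triangular, so the value of $W_j$ is a non-zero constant times $\{y\}^l$. The total exponent of $y_i$ in the arguments is $c_il$. Given real numbers $\tau_i<\hat u(y_i)$, there is a constant $C$ such that $u(y_i^e)\geq e\tau_i-C$ for all $e\geq0$. Therefore
$$u(\{y\}^l)\geq l\sum c_i\tau_i-cl-o(l),$$
and \eqref{e_jac} follows on letting $j\to\infty$.

Consider functions $\phi\geq\hat u$ on the homogeneous elements of $\RR$, zero on $\CC^*$, which satisfy \eqref{e_jac}, the inequalities of \eqref{d_filtration} for sums and products, and $\phi(f^e)=e\phi(f)$. If $\phi(g)<\infty$, then the increasing limit
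$$\phi_g(f)=\lim_e\bigl(\phi(fg^e)-e\phi(g)\bigr)$$
is another such function, because $\{g^ey\}=g^{ec}\{y\}$. Now impose the further condition $\phi(hf)=\hat u(h)+\phi(f)$ for all $f$. It holds for $\hat u_h$, and it passes from $\phi$ to $\phi_g$. All of our conditions pass to the supremum of a chain, so there is a maximal $\phi$. Then $\phi_g=\phi$ whenever $\phi(g)<\infty$. Thus $\phi(fg)=\phi(f)+\phi(g)$ for all $f$ and $g$.

Suppose that $\phi$ is infinite on a non-zero element. The elements of infinite value then define a proper irreducible subvariety of the affine variety $\{h\neq0\}$. Pick a smooth point $w$ of it. Pick regular functions $x_i$ which are coordinates on $X$ at $w$, such that $x_n$ vanishes on the subvariety and $dx_1,\dots,dx_r$ are a basis of $\F^*$ at $w$. Write $x_i=y_i/y_0$, where $y_0$ is a power of $h$. Then $\{y\}$ does not vanish at $w$, so that $\phi(\{y\})<\infty$, whilst $\phi(y_n)=\infty$. As $c_n>0$, this contradicts \eqref{e_jac}.

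So $\xi(s/s')=\phi(s)-\phi(s')$, for $s$ and $s'$ of equal degree, defines a valuation of $\CC(X)$. It is non-negative on $\RR_0$, and so it has a centre on $X$. There is a constant $\theta$ such that
$$\phi(s)=\xi(s)-m\sigma_\xi(L)+m\theta\qquad\text{for all $s\in\RR_m$}.$$
This gives (1). As $\phi\geq0$ we have $\theta\geq0$, and $\hat u(h)=\phi(h)\geq\theta\deg h$. Finally \eqref{e_jac} reads $-\xi([x])\leq c+\theta-\sigma_\xi(L)$, which gives (2).
\end{proof}

\section{Zariski decompositions}\label{s_zariski}

\begin{theorem}\label{t_zariski}
Suppose that $K_t+\Delta$ is big and uniformly klt.

Then there is a resolution $g\colon Y\to X$ such that $N=\sum_{F\subset Y}\sigma_F(K_t+\Delta)F$ is a $\Q$-divisor and $P=g^*(K_t+\Delta)-N$ is nef.
\end{theorem}

Note that then $\sigma_F(K_t+\Delta)=\ord_FN$ for every $F$ over $X$.

Let $\Omega$ be the field of Hahn series over $\CC$ with real exponents. Write $\val$ for its valuation and $\Omega^\circ$ for its valuation ring. The residue field is $\CC$.

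\begin{lemma}\label{l_finite}
There are finitely many $\Q$-Cartier divisors $D_i$ with the following property. If $v$ is a valuation centred on $X$, which is induced by a $\CC$-embedding $\CC(X)\subset\Omega$, then $\sigma_v(L)=v(D_i)$ for some $i$.
\end{lemma}
\begin{proof}
Pick $m_0$ and $G\geq0$ on $\tilde X$ such that $m_0L\sim A_{\tilde X}+G$. For $m>m_0$, let $U_m\subset\RR_m$ be a finite dimensional subspace which generates $\RR_m$ over $\RR_0$. By the facts recalled in \S\ref{s_notation}, for each valuation $\xi$ there is an $s\in U_m$ such that
$$\xi(s)\leq m\sigma_\xi(L)+\xi(G).$$
Fix an integer $d>C_G+1$. Put $m_1=m_0+d^{n+1}+1$ and $U=\bigoplus_{m_0<m\leq m_1}U_m$. None of this depends on $v$.

The valuation $v$ gives an $\Omega$-point of $X$. Lift it to a point $x\in V(\Omega)$ such that
$$\val s(x)=v(s)-m\sigma_v(L)\geq0\qquad\text{for $s\in\RR_m$}.$$
For $z\in\RR\otimes\Omega$, let $\nu(z)$ be the order of vanishing of $z$ at the point $x$ of $V_\Omega$. Let $w(z)$ be the largest value of $\val\omega$, for $\omega\in\Omega$ such that $z\in\omega(\RR\otimes\Omega^\circ)$. Put
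$$I=\{z\in U\otimes\Omega\mid\nu(z)\geq d\},$$
and let $I_0\subset U$ be the reduction of $I\cap(U\otimes\Omega^\circ)$. The subspaces $I$ and $I_0$ have the same codimension, which is at most $d^{n+1}$.

We claim that $I_0$ is not graded. For $T>0$ put $\mu=Tw+\nu$, and for $f\in\RR$ put
$$u(f)=\sup\Bigl\{\min_i\mu(z_i)\Bigm|f\otimes1=\sum z_i\Bigr\}.$$
The map $W_j$ is defined over $\CC$ and preserves $\RR$, so $w(W_j(z_\bullet))\geq\sum w(z_i)$. It is a differential operator of total order $cl$, regular at $x$, so $\nu(W_j(z_\bullet))\geq\sum\nu(z_i)-cl$. By multilinearity, $u$ is a Wronskian filtration. Here $u(1)=0$ follows from the bound
$$u(f)\leq T\val f(x),$$
which holds because each $z_i$ either vanishes at $x$ or has $\mu(z_i)=Tw(z_i)\leq T\val z_i(x)$. The same bound holds for $\hat u$.

Each member of a basis of $I_0$ is a sum $z+z'$, with $z\in I$, $w(z)\geq0$ and $w(z')>0$. So we may choose $T$ so large that $u\geq d$ on $I_0$. By the definition of $\sigma_v(L)$, we may then choose a homogeneous multiple $h$ of $h_0$ such that $T\val h(x)\leq\deg h/m_1$. Now \eqref{l_valuation} gives $\xi$ and $\theta\leq1/m_1$, and \eqref{l_izumi} gives $\xi(G)\leq C_G$. Hence each $U_m$, $m_0<m\leq m_1$, has an element $s$ with
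$$u(s)\leq\xi(G)+m\theta<d.$$
Thus $I_0$ contains none of these $d^{n+1}+1$ subspaces. If it were graded its codimension would exceed $d^{n+1}$. This proves the claim.

The divisor $L$ identifies $V$ with $X\times\mathbb G_m$ over the generic point of $X$. The second coordinate $\omega$ of $x$ satisfies $\val\omega=v(L)-\sigma_v(L)$. Let $I_1\subset U\otimes\CC(X)$ be the space of elements which vanish to order $d$ at the $\CC(X)$-point of $V$ given by the generic point of $X$ and $1\in\mathbb G_m$. Let $p_J\in\CC(X)$ be its Pl\"ucker coordinates in a homogeneous basis of $U$, and let $e_J$ be their weights. These do not depend on $v$.

The Pl\"ucker coordinates of $I$ are $p_J\omega^{-e_J}$, and those of minimal value give the non-zero coordinates of $I_0$. As $I_0$ is not fixed by $\mathbb G_m$, the minimum is attained at two indices $J$ and $J'$ of different weights. So $\val\omega=v(p_J/p_{J'})/(e_J-e_{J'})$. We take for the $D_i$ the divisors $L-\operatorname{div}(p_J/p_{J'})/(e_J-e_{J'})$.
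\end{proof}

\begin{proof}[Proof of \eqref{t_zariski}]
Pick $g$ such that the union of the supports of the $g^*D_i$ is snc, and such that near each point of $Y$ the divisors $g^*D_i$ are totally ordered. Let $y\in Y$ be a closed point. Take coordinates $y_1,\dots,y_n$ at $y$, such that each $g^*D_i$ is supported on the coordinate divisors $F_1,\dots,F_n$. For $\alpha\in\R^n_{\geq0}$, let $v_\alpha$ be the monomial valuation with weights $\alpha$. The function $\sigma(\alpha)=\sigma_{v_\alpha}(L)$ is an infimum of linear functions. So it is concave and upper semicontinuous, and it is continuous on the open orthant.

If the $\alpha_i$ are independent over $\Q$, then $v_\alpha$ is induced by an embedding of $\CC[[y_1,\dots,y_n]]$ in $\Omega$. By \eqref{l_finite} and continuity, $\sigma$ agrees at each point of the open orthant with one of the linear functions $\alpha\mapsto v_\alpha(D_i)$. Two of these functions either coincide or differ everywhere on the open orthant. By connectedness, $\sigma$ agrees there with a single one, say $\ell$.

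If $\mathbf e_i$ are the unit vectors, then $\sigma(\mathbf e_i)\geq\ell(\mathbf e_i)$ by semicontinuity, and $\sum\sigma(\mathbf e_i)\leq\sigma(1,\dots,1)=\sum\ell(\mathbf e_i)$ by concavity. So $\sigma_{F_i}(L)=\ell(\mathbf e_i)$ is rational, and
$$\sigma_{\ord_y}(L)=\sum\sigma_{F_i}(L).$$
Every prime divisor occurs as some $F_i$, so $N$ is a $\Q$-divisor, and $\sigma_{\ord_y}(P)=0$ for all $y$. Hence $\J(\|mP\|)=\OO_Y$ whenever $mP$ is Cartier. Thus $mP+A_Y$ is free, and $P$ is nef.
\end{proof}

\section{Contracting divisors}\label{s_contract}

\begin{lemma}\label{l_positive}
Let $(Y,S+B)$ be a $\Q$-factorial dlt pair, where $S$ is reduced, and let $\F$ be a foliation on $Y$. Let $E$ be a component of $S$, and let $Q$ be a component of a general fibre of $E$ over its image in $Z$, of dimension $d\geq1$.

If $(K_Y+S+B)|_Q$ is pseudo-effective, then $(K_\F^S+B)\cdot H^{d-1}\cdot Q\geq0$ for every ample $H$.
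\end{lemma}
\begin{proof}
Write $(K_Y+S+B)|_Q=K_Q+\Theta$, so that $(Q,\Theta)$ is log canonical. Apply \eqref{t_cp} on a log resolution, with the exceptional divisors added to the boundary, and with $\gamma$ the pullback of $H^{d-1}$. As $\gamma$ is represented by general complete intersection curves, we may ignore subsets of codimension two in $Q$. We may also take the cover $\pi$ as ramified as we like.

At a general point of a prime divisor of $E$, the pair $(Y,S)$ is analytically the quotient of an snc pair by a cyclic group, of order $m$ say, acting freely in codimension one \cite[Chapter 3]{Kollar13}. Take coordinates upstairs in which $E$ is $y_0=0$ and the prime divisor is $y_0=y_1=0$. Let $\beta$ be the order in $y_1$ of the pullback of $S-E+B$, restricted to $y_0=0$. The different has coefficient $1-(1-\beta)/m$. So the orbifold forms of $E$ are generated by $y_1^{-\beta}dy_1,dy_2,\dots$.

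Define a bundle $\mathcal E$ on the cover of $Q$, generically equal to the pullback of $\Omega^1_Y(\log E)$, by the local generators
$$\dlog y_0,\quad y_1^{-\beta}dy_1,\quad dy_2,\quad dy_3,\ \dots.$$
Their span does not depend on the coordinates. The bundle $\mathcal E$ has a filtration whose quotients are the conormal bundle of $Q$ in $E$, which is trivial, the bundle $\pi^*\Omega^1(Q,\Theta)$, and, by the residue, a trivial line bundle. So all quotients of $\mathcal E$ have non-negative degree. The same then holds for the tensor powers of $\mathcal E$ \cite[\S2]{CP}.

In the local coordinates, restriction to the leaves maps $\Omega^r(\log S)$ to $\OO(K_\F^S)$, and it is surjective at a general point of $E$. So it is defined on $\bigwedge^r\mathcal E$, with poles bounded by the pullback of $B|_Q$. For $e$ sufficiently divisible, we get a non-zero map from $(\bigwedge^r\mathcal E)^{\otimes e}$ to $\pi^*\OO_Q(e(K_\F^S+B))$. The result follows.
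\end{proof}

\begin{lemma}\label{l_zero}
Let $(Y,S+B)$ and $\F$ be as in \eqref{l_positive}, and let $P$ be a nef and big $\Q$-divisor. Let $\Xi\geq0$ be a $\Q$-divisor supported on $S$. Assume that
\begin{enumerate}
\item $P$ is not big on any component of $\Xi$,
\item for some rational $\mu\geq0$, the divisor $K_Y+S+B+\mu P$ is pseudo-effective on every component of $\Xi$, and
\item $\Xi\sim_\Q\alpha(K_\F^S+B)+\beta(K_Y+S+B)+\kappa P+R$, where $\alpha,\beta\geq0$, $\kappa\in\Q$, and $R\geq0$ has no component in common with $\Xi$.
\end{enumerate}

Then $\Xi=0$.
\end{lemma}
\begin{proof}
Suppose not. Write $P\sim_\Q H+G$, where $H$ is ample and $G\geq0$. Take $s\geq0$ maximal such that $G-s\Xi\geq0$, and let $E$ be a component of $\Xi$ which does not occur in $G-s\Xi$. Let $Q$ be a component of a very general fibre of $E$, of dimension $d$. By (1), the numerical dimension $\nu$ of $P|_Q$ is less than $d$. The class $\gamma=P^\nu\cdot H^{d-1-\nu}\cdot Q$ satisfies $P\cdot\gamma=0$ and $H\cdot\gamma>0$. It is the limit of positive multiples of $(P+\eta H)^{d-1}\cdot Q$, as $\eta\to0$.

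Add to $B$ a general divisor $\Q$-linearly equivalent to $\mu P+\eta H$, apply \eqref{l_positive}, and let $\eta\to0$. We get $(K_\F^S+B)\cdot\gamma\geq0$. By (2) and (3), $\Xi\cdot\gamma\geq0$. But then
$$0=P\cdot\gamma=H\cdot\gamma+(G-s\Xi)\cdot\gamma+s\,\Xi\cdot\gamma>0.\qedhere$$
\end{proof}

\begin{lemma}\label{l_null}
Let $P$ be a nef and big Cartier divisor on a smooth variety $Y$, and let $E$ be a prime divisor. If $H^0(Y,mP+E)=H^0(Y,mP)$ for all large $m$, then $P|_E$ is not big.
\end{lemma}
\begin{proof}
Let $H$ be ample. For some $l$ we may write $lP+E-K_Y-H\sim jE+G$, where $j\geq1$ and $G\geq0$ does not contain $E$. By Kodaira vanishing, for $m\geq l$ every section of $mP+E-G$ on the scheme $jE$ lifts to $Y$.

Localise at the generic point of the image of $E$ in $Z$. Then $jE$ is projective over an Artinian ring, of dimension $d$ say. Suppose that $P|_E$ is big, so that $v=P^d\cdot E>0$. By asymptotic Riemann--Roch for nef divisors \cite[VI.2.15]{Kollar96}, the module of sections of $mP+E-G$ on $jE$ has length $(j+o(1))vm^d/d!$. The submodule of those which vanish on $E$ has length $(j-1+o(1))vm^d/d!$. So some section of $mP+E$ does not vanish on $E$, contrary to our assumption.
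\end{proof}

\begin{lemma}\label{l_dlt}
Suppose that $K_t+\Delta$ is log canonical, $0\leq B\leq\Delta$, and $K_X+B$ is $\Q$-Cartier. Let $\rho\colon X'\to X$ be a $\Q$-factorial dlt modification of $(X,B)$.

Then $a_t(F)=0$ for every $\rho$-exceptional divisor $F$. If $t<1$, then $(X,B)$ is log canonical.
\end{lemma}
\begin{proof}
Let $S$ be the reduced exceptional divisor, and let $B'$ and $\Delta'$ be the strict transforms of $B$ and $\Delta$. By definition \cite[Theorem 1.34]{Kollar13}, $(X',S+B')$ is dlt and $K_{X'}+S+B'=\rho^*(K_X+B)-N$ is $\rho$-nef. So $N\geq0$, with equality exactly when $(X,B)$ is log canonical. Over an affine open subset of $X$, small enough that $K_X+B\sim_\Q K_t+\Delta\sim_\Q0$, we have
$$\sum_{F\subset S}a_t(F)F+(1-t)N\sim_\Q t(K_\F^S+B')+(\Delta'-B').$$
Apply \eqref{l_zero} over this subset, with $P=0$.
\end{proof}

\begin{theorem}\label{t_valuative}
Under the hypotheses of \eqref{t_key}, there is a rational number $\lambda>0$ and a big $\Q$-Cartier divisor $M$ such that $\lambda D-(K_X+B+M)$ is ample and
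$$\sigma_F(M)\leq a(F;X,B)+\lambda\sigma_F(D)\qquad\text{for every $F$.}$$
\end{theorem}
\begin{proof}
Pick an ample $\Q$-divisor $A$ such that $D-(K_t+\Delta+A)$ is ample, and put $K=K_X+B+A$. For large $\lambda$, pick a $\Q$-Cartier divisor $M$ close to $\lambda D-K+A/2$. Then $M$ is big, and the divisors
$$\lambda D-(K_X+B+M),\qquad M-\lambda D+K,\qquad M/\lambda-(K_t+\Delta+A)$$
are ample.

Take $\rho\colon X'\to X$ as in \eqref{l_dlt}. By that lemma, $\rho^*(K_t+\Delta)=K_{t,X'}+\Delta'$, where $\Delta'\geq0$. Let $H$ be any ample $\Q$-divisor on $X'$, and put
$$D'=\rho^*M/\lambda+H=\rho^*(K_t+\Delta+A)+H'.$$
Then $H'$ is ample. For small rational $s>0$ we have
$$D'\sim_\Q(1-s)(K_{t,X'}+\Delta')+sK_{X'}+H'',$$
where $H''$ is $1/e$ times a general very ample divisor, and $e$ is as large as we please. The right hand side has parameter $(1-s)t<1$, and its log discrepancies are at least $s\,a(F;X',0)-\ord_FH''$. As $X'$ is klt, it is uniformly klt for large $e$. So \eqref{t_zariski} gives $g\colon Y\to X'$ and a decomposition $g^*D'=P+N$.

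Put $h=\rho\circ g$. Let $S$ be the reduced divisor whose components are those of $N$ and the $h$-exceptional divisors. Let $B^\circ$ and $\Delta^\circ$ be the strict transforms of $B$ and $\Delta$, with the components of $S$ omitted. Let $\Gamma\sim_\Q h^*A$ be general. Passing to a higher model, we may assume that $(Y,S+B^\circ+\Gamma)$ is snc. Put $\Xi=N+\sum_{F\subset S}a_t(F)F$. By the definition of $a_t$,
$$\Xi\sim_\Q t(K_\F^S+B^\circ+\Gamma)+(1-t)(K_Y+S+B^\circ+\Gamma)-P+(\Delta^\circ-B^\circ)+g^*H'.$$
By \eqref{l_dlt}, each component of $\Xi$ is $g$-exceptional or is a component of $N$. So \eqref{l_null} shows that $P$ is not big on it.

Pick $\mu$ so large that $K_Y+S+B^\circ+\Gamma+\mu P$ is big and $\mu$ exceeds $2n$ times the Cartier index of $P$. Run the MMP for this divisor, with scaling of an ample divisor. By the bound on lengths of extremal rays, every step is $P$-trivial, and is a step of the $(K_Y+S+B^\circ+\Gamma)$-MMP. By \cite{BCHM}, either the MMP terminates or the scaling numbers tend to zero. So after finitely many steps $\psi\colon Y\dashrightarrow Y'$, our divisor is a limit of movable divisors. In particular it is pseudo-effective on every prime divisor. Now \eqref{l_zero} applies on $Y'$, and gives $\psi_*\Xi=0$. Therefore $\psi_*N=0$.

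Fix $F$. For an $\R$-divisor $G$ on $Y$, put $\delta(G)=\ord_FG-\ord_F\psi_*G$. The function $\delta$ is linear and is invariant under $\R$-linear equivalence. If $G$ is big then $\delta(G)\leq\sigma_F(G)$. As $\psi$ is $P$-trivial and contracts $N$,
$$\delta(g^*D')=\ord_FN=\sigma_F(D').$$
Write $h^*(K_X+B)=K_Y+B_Y$. Then $B_Y\leq S+B^\circ$, and $Y'$ is $\Q$-factorial, so that
$$0\leq a(F;Y',\psi_*(B_Y+\Gamma))\leq a(F;X,B)+\delta(h^*K).$$
Since $\lambda D'-\rho^*(\lambda D-K)$ is ample, it follows that
$$\lambda\sigma_F(D')\leq\lambda\delta(h^*D)-\delta(h^*K)\leq\lambda\sigma_F(D)+a(F;X,B).$$
It remains to let $H$ tend to zero.
\end{proof}

\section{Lifting from log canonical centres}\label{s_extend}

\begin{theorem}\label{t_uniform}
Let $(X,B)$ be a log canonical pair. Let $M$ be a big $\Q$-Cartier divisor, let $A$ be an ample $\Q$-divisor and let $\delta>0$.

Then for all sufficiently divisible $k$, and for every $F$,
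$$\ord_F\bb_k(M+A)/k\leq(1+\delta)\sigma_F(M)+\delta\,a(F;X,B).$$
\end{theorem}

The point is that there is no error at all when both terms on the right vanish.

We may assume that $M$ is Cartier, and we use the same letter for its pullbacks. Fix a log resolution $\rho\colon Y\to X$ and write $K_Y+B_Y=\rho^*(K_X+B)$. We require that the inverse image of each log canonical centre is a divisor, and that these divisors, $B_Y$ and the exceptional locus together have snc support. Put
$$\J_l=\J(\|lM+A_Y\|),\qquad\tau_l(\xi)=\xi(\J_l)/l,\qquad\tau=\sup_l\tau_l.$$
The sheaf $\J_l\otimes\OO_Y(lM+2A_Y)$ is globally generated, and $\tau_l(F)\leq\sigma_F(M)$. As $\J_{kl}\subset\J(\|k(lM+A_Y)\|)\subset\J_l^k$, we have $\tau_l\leq\tau_{kl}$.

\begin{lemma}\label{l_fibres}
The function $\tau$ is constant on the fibres of $Y^\beth\to X^\beth$.
\end{lemma}
\begin{proof}
Two points of a fibre are represented by points $y$ and $y'$ of $Y$, with the same image in $X$, over some complete, algebraically closed, non-trivially valued field. The fibres of $\rho$ are connected, so we may assume that $y$ and $y'$ lie on an integral curve $C$ in a fibre. Let $b<\tau_l(y')$. By continuity, infinitely many points $y_j$ of $C$ have $\tau_l(y_j)>b$. So evaluation at $y$, on $H^0(C,2A_Y)$, is a linear combination of the evaluations at finitely many $y_j$.

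Now $M$ is trivial on $C$, and every section of $\J_{kl}\otimes\OO_Y(klM+2A_Y)$ has value at least $klb$ at each $y_j$. So its value at $y$ is at least $klb$ minus a constant independent of $k$. These sections generate, so that $\tau(y)\geq b$. Thus $\tau(y)\geq\tau(y')$, and we conclude by symmetry.
\end{proof}

Call a subvariety of $Y$ \textit{good} if no $\J_l$ vanishes on it. By \eqref{l_fibres}, applied to trivial valuations, this depends only on its image in $X$. Let $S$ be the sum of the good components of $B_Y$ of coefficient one. By our choice of $\rho$, a proper stratum of $S$ with image $W$ lies in a component of $S$ with image $W$. In particular every stratum of $S$ is good.

Let $\Theta$ be the sum of $S$ and the part of $B_Y$ with coefficients in $(0,1)$. Pick $e$ such that $\J_e$ vanishes on the remaining components of $B_Y$ of coefficient one. If $e$ divides $l$, then
\begin{equation}\tag{$\ddagger$}\label{e_compare}
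a(F;Y,\Theta)\leq a(F;X,B)+e\,\tau_l(F).
\end{equation}

\begin{claim}\label{c_strata}
If the support of $\zeta\in Y^\beth$ is a stratum of $S$, then $\sigma_\zeta(M+A)\leq\tau(\zeta)$ for every ample $\Q$-divisor $A$ on $X$.
\end{claim}

We first show how to make such inequalities uniform. We use the standard fact that if an ideal vanishes on no log canonical centre of a log canonical pair, then its order along $F$ is at most a constant times the log discrepancy of $F$.

\begin{lemma}\label{l_dini}
Let $T$ be a sum of components of $S$, and suppose that \eqref{c_strata} holds for the strata of $S-T$. Let $A$ be ample and let $\delta>0$.

Then for all sufficiently divisible $k$ and $l$, and for every $F$,
$$\ord_F\bb_k(M+A)/k\leq\tau_l(F)+\delta\,a(F;Y,\Theta-T).$$
\end{lemma}
\begin{proof}
Let $\mathcal C\subset Y^\beth$ be the closure of the set of valuations $c\ord_F$ such that $c\,a(F;Y,\Theta-T)\leq1$. Each $\tau_l$ is bounded on $\mathcal C$.

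Let $\zeta\in\mathcal C$, and let $S'$ be the sum of the components of $S-T$ which contain its support. As $\zeta$ is finite on the other components, it is a limit of valuations of bounded log discrepancy for $(Y,S')$. It is infinite on the ideal of its support. So the support contains a stratum of $S'$, and hence it is a stratum.

By \eqref{c_strata}, $\sigma_\zeta(M+A)\leq\tau(\zeta)$. The left hand side is finite, by \eqref{c_strata} for the trivial valuation with the same support. So $\zeta(\bb_k(M+A))/k<\tau_l(\zeta)+\delta$ for some $k$ and $l$. This condition is open, and it persists for multiples of $k$ and $l$. By compactness it holds on all of $\mathcal C$, for sufficiently divisible $k$ and $l$. The result follows by homogeneity.
\end{proof}

\begin{proof}[Proof of \eqref{c_strata}]
We may assume that $\tau(\zeta)$ is finite. It suffices to find an ample divisor $A_0$ on $X$ and, for each large $m$, a section $s$ of $L_m=(m+1)M+A_0$, such that
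$$\zeta(s)\leq(m+1)\tau(\zeta)+O(1).$$
If the support is $Y$, multiply a suitable section of $\J_{m+1}\otimes\OO_Y((m+1)M+2A_Y)$ by a fixed non-zero section of $\rho^*A_0-2A_Y$.

Otherwise let $W$ be the image of the support, and let $\omega_0$ be the restriction of $\zeta$ to $\CC(W)$. We use descending induction on $\dim W$. Let $W'$ be the union of those images of strata of $S$ which do not contain $W$. Let $T$ be the sum of the components of $S$ which map into $W\cup W'$. The image of every stratum of $S-T$ strictly contains $W$, so \eqref{l_dini} applies.

Fix an ample divisor $A$. Given $m>e+1$, put $\delta=(m+1)^{-2}$ and $a'(F)=a(F;Y,\Theta-T)$. Pick $k$, and $l$ divisible by $e$, such that $\bb=\bb_k(M+A/m)$ satisfies
\begin{equation}\tag{a}\label{e_a}
\ord_F\bb/k\leq\tau_l(F)+\delta a'(F).
\end{equation}

\smallskip
\textit{Step 1: a section on $W$.} Let $T_i$ be the components of $T$ which dominate $W$. Let $a_i$ be the log discrepancy function of $(T_i,(\Theta-T_i)|_{T_i})$. Fix a resolution $\tilde W\to W$. There is a divisor $E\geq0$ on $\tilde W$ such that, whenever a divisorial valuation $\xi$ over $T_i$ restricts to $\omega$ on $\CC(W)$,
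\begin{equation}\tag{b}\label{e_b}
a_i(\xi)+\omega(E)\geq a(\omega;\tilde W,0).
\end{equation}
To see this, give $T_i$ the support of $(\Theta-T_i)|_{T_i}$ as boundary. It is then log smooth over a dense open subset of $W$. So for a suitable $E$, an equation of $E$ times a local generator of the logarithmic top forms of $T_i$ is a wedge product of a regular top form of $\tilde W$ and a form which is logarithmic at $\xi$. Logarithmic forms at $\omega$ pull back to logarithmic forms at $\xi$, and comparing orders gives \eqref{e_b}.

Fix a subvariety $Q\subset Y$ which is generically finite onto $W$, of degree $d$. It is good. Fix an ample divisor $A_1$ on $X$ and a non-zero section $s_0$ of $(\rho^*A_1-2A_Y)|_Q$.

Let $\mathcal C_i$ be the closure of the set of multiples $\xi$ of divisorial valuations over $T_i$ with $a_i(\xi)\leq1$. The function $\tau_l$ is bounded on $\mathcal C_i$. The pairs $(\xi,\xi')\in\mathcal C_i\times Q^\beth$ with the same image in $X^\beth$ form a compact set, on which $\tau_l(\xi)\leq\tau(\xi')$ by \eqref{l_fibres}. Arguing as in \eqref{l_dini}, we find $l'\geq m+1$ such that
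$$\tau_l(\xi)\leq\tau_{l'}(\xi')+\delta a_i(\xi)$$
for every divisorial $\xi$ over $T_i$, and every $\xi'\in Q^\beth$ with the same image.

Take a general section of $\J_{l'}\otimes\OO_Y(l'M+2A_Y)$, restrict it to $Q$, multiply by $s_0$, and take the norm to $\tilde W$. Dividing its divisor by $dl'$, we get $0\leq G\sim_\Q M+A_1/l'$ on $\tilde W$. For $\xi$ and $\omega$ as in \eqref{e_b},
$$\omega(G)\geq\tau_l(\xi)-\delta a_i(\xi),\qquad\text{and}\qquad\omega_0(G)\leq\tau(\zeta)+O(1/l').$$
The second inequality holds by \eqref{l_fibres}, since a general section has value $l'\tau_{l'}(\xi')$ at each of the finitely many valuations $\xi'$ of $Q$ over $\omega_0$.

The sheaf $\J((m+1)G)\otimes\OO_{\tilde W}((m+1)M+A_1+A_{\tilde W})$ is globally generated. So it has a section $g_0$ with $\omega_0(g_0)\leq(m+1)\omega_0(G)$. Choose $A_0$ sufficiently ample, independently of $m$. Multiply $g_0$ by a fixed non-zero section of $A_0-A_1-A_{\tilde W}$, which is the product of a section vanishing on $E$ and a section coming from $W$ that lies in the product of the conductor and the ideal of $W'$. We obtain a section $g$ of $L_m$ on $W\cup W'$, which is zero on $W'$, such that
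$$\omega_0(g)\leq(m+1)\tau(\zeta)+O(1).$$
By the definition of the multiplier ideal and \eqref{e_b},
$$\xi(g)+a_i(\xi)\geq(m+1)(\tau_l(\xi)-\delta a_i(\xi)).$$
The left hand side is also at least $a_i(\xi)$. Averaging these two bounds, with weights $m$ and $1$, gives
\begin{equation}\tag{c}\label{e_c}
\xi(g)+a_i(\xi)>m\tau_l(\xi)\qquad\text{whenever $a_i(\xi)>0$.}
\end{equation}
It remains to extend $g|_W$ to $X$.

\smallskip
\textit{Step 2: local lifts.} Let $\mu\colon Y'\to Y$ be a log resolution of $\J_l$ and $\Theta$, which is an isomorphism outside the zero locus of $\J_l$. Let $C$ be $m/l$ times the divisor of $\J_l$ on $Y'$. Write $K_{Y'}+\Theta'=\mu^*(K_Y+\Theta)$, let $S'$ and $T'$ be the strict transforms of $S$ and $T$, and put
$$R=\lfloor\Theta'-S'+C\rfloor,\qquad\mathcal I=\mu_*\OO_{Y'}(-R)\subset\OO_Y.$$
The support of $R$ contains no stratum of $S'$. Apply \eqref{e_c} to the components of the restriction of $R$ to $T'$. It shows that the pullback of $g$ is a section of $\OO_{T'}(L_m-R)$.

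The divisor
$$-R-T'-(K_{Y'}+S'-T'+\{\Theta'-S'+C\})=-\mu^*(K_Y+\Theta)-C$$
is $\mu$-semiample. By (1) of \eqref{t_vanish}, $R^1\mu_*\OO_{Y'}(-R-T')$ has no non-zero section supported on $T$. So there is an open cover of $Y$, and sections $g_j$ of $\mathcal I\otimes\OO_Y(L_m)$ on its members, which restrict to $g$ on $T$.

Let $h$ be a local section of $\mathcal I\cap\OO_Y(-T)$, and let $F$ be centred where $h$ is defined. As $(Y',\Theta'+C-R)$ is log canonical, $\ord_Fh+a(F;Y,\Theta)\geq m\tau_l(F)$. As $h$ vanishes on $T$, the same quantity is at least $a'(F)$. Put $m'=m-1-e$. Averaging with weights $m-1$ and $1$, and using \eqref{e_compare} and \eqref{e_a}, we get
\begin{equation}\tag{d}\label{e_d}
\ord_Fh+a(F;X,B)\geq m'\tau_l(F)+\frac{a'(F)}m>\frac{m'}k\ord_F\bb,
\end{equation}
whenever $a'(F)>0$.

\smallskip
\textit{Step 3: the global lift.} Let $\rho_1\colon Y_1\to Y\to X$ be a log resolution of $\bb$ and $B$. Let $N_1$ be the divisor of $\bb$ on $Y_1$, and write
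$$K_{Y_1}+B_1=\rho_1^*(K_X+B)+\frac{m'}kN_1.$$
Let $S_1$ be the sum of the prime divisors $F\subset Y_1$ with $a'(F)=0$. By \eqref{e_a}, these have coefficient one in $B_1$. The strata of $S_1$ map onto strata of $S-T$, so none of them maps into $W\cup W'$. Put $N=\rho_1^*L_m-\lfloor B_1\rfloor+S_1$. Then $N-(K_{Y_1}+S_1+\{B_1\})$ is the sum of a semiample divisor and the pullback of
$$(e+2)M+A_0-(K_X+B)-\frac{m'}mA,$$
which is ample by our choice of $A_0$.

By \eqref{e_d}, the differences $g_j-g_{j'}$ form a cocycle with values in $\OO_{Y_1}(N)$. Over the complement of $W\cup W'$, the $g_j$ themselves are sections of $\OO_{Y_1}(N)$. So the image of the cocycle in $H^0(X,R^1\rho_{1*}\OO_{Y_1}(N))$ is supported on $W\cup W'$, and it vanishes by (1) of \eqref{t_vanish}. By (2) of \eqref{t_vanish}, $H^1(X,\rho_{1*}\OO_{Y_1}(N))=0$. Hence $g_j-g_{j'}=h_j-h_{j'}$, for sections $h_j$ of $\OO_{Y_1}(N)$.

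As rational sections of $L_m$, the $h_j$ have poles only along exceptional divisors, and they vanish along the strict transform of $T$. Since $X$ is normal, the $g_j-h_j$ glue to a section $s\in H^0(X,L_m)$, and $s|_W=g|_W$.
\end{proof}

\begin{proof}[Proof of \eqref{t_uniform}]
Apply \eqref{l_dini} with $T=0$ and with $\delta/e$ in place of $\delta$. Then use \eqref{e_compare} and the inequality $\tau_l(F)\leq\sigma_F(M)$.
\end{proof}

\begin{proof}[Proof of \eqref{t_key}]
Take $\lambda$ and $M$ from \eqref{t_valuative}. Pick an ample $\Q$-divisor $A$ and a rational $\delta>0$, so small that $\lambda D-(K_X+B)-(M+A)/(1+2\delta)$ is ample. By \eqref{t_uniform}, for some $k$ and every $F$,
$$\frac{\ord_F\bb_k(M+A)}{k(1+2\delta)}\leq a(F;X,B)+\lambda\sigma_F(D).$$
Let $C$ be a general member of $|k(M+A)|$, divided by $k(1+2\delta)$. Then (1) holds. On a log resolution of $B$ and the base ideal, the crepant pullback of $B+C$ is snc. Its coefficients exceed one by a divisor $N\leq\lambda\sum\sigma_E(D)E$. So for every $F$ we have $a(F;X,B+C)\geq-\ord_FN\geq-\lambda\sigma_F(D)$, which is (2).
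\end{proof}

\begin{proof}[Proof of \eqref{t_finite} and \eqref{t_compare}]
Combine \eqref{t_key} and \eqref{l_implies}.
\end{proof}

\begin{proof}[Proof of \eqref{t_flip}]
We allow any log canonical structure $(X,\F,\Delta,t)$, and we may assume that $Z$ is affine. By \eqref{t_compare} with $L=0$, there is a log canonical pair $(X,B')$ such that $-(K_X+B')$ is ample. For small rational $\eta>0$, the divisor $\eta(K_t+\Delta)-(K_X+B')$ is ample. Adding a general member of it to $B'$, we get a log canonical pair $(X,B'')$ with
$$K_X+B''\sim_\Q\eta(K_t+\Delta).$$
Its flip exists by \cite{Birkar12,HX}, and this is also the flip of $K_t+\Delta$.
\end{proof}

\begin{proof}[Proof of \eqref{c_mmp}]
If $K_t+\Delta$ is not nef, pick an ample $\R$-divisor $H$ such that $L=K_t+\Delta+H$ is nef but not ample. By \eqref{t_compare}, the face of the cone of curves on which $L$ vanishes is negative for a log canonical pair $(X,B')$. So any extremal ray of this face can be contracted \cite{Fujino}. The contraction, or its flip, is a step of the MMP for both $K_X+B'$ and $K_t+\Delta$. If the step is birational, the new variety is therefore $\Q$-factorial and log canonical. The log discrepancies $a_t(F)$ do not decrease, by negativity of contraction, and so we may continue with $B=0$.

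Now suppose that $D=K_t+\Delta+A$ is pseudo-effective. Apply \eqref{t_finite} to divisors $D_i$ which span $N^1(X)$ and which include $D$ and an ample divisor. The support of the resulting ring is a rational polyhedral cone $\mathcal C$ spanning $N^1(X)$. It contains an ample divisor, and it contains $D$, being closed. Any $\Q$-divisor numerically equivalent to a non-zero element of $\mathcal C$ is a positive multiple of the sum of $K_t+\Delta$ and an ample divisor. So its section ring is finitely generated. These are the hypotheses of \cite[Theorem 1.1]{KKL}, which gives a $D$-negative birational contraction to a $\Q$-factorial projective variety on which $D$ is nef.
\end{proof}

\end{document}
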